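\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{?}[Th]{Problem}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The Merino--Welsh conjecture for simple graphs]{The Merino--Welsh conjecture for simple graphs, and Jackson's inequality below the matroid threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Merino and Welsh conjectured that every loopless, bridgeless multigraph $G$ satisfies
$$\max(T_G(2,0),T_G(0,2))\geqslant T_G(1,1).$$
Jackson showed that $T_G(x,0)T_G(0,x)\geqslant T_G(1,1)^2$ for $x=3$. Csikv\'ari reduced the constant to $2.35$, and Liu reduced it to $2.22668\ldots$, which is optimal for matroids. We go below this threshold for graphs by proving that
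$$T_G(2.07,0)T_G(0,2.07)\geqslant T_G(1,1)^2.$$
We also prove the Merino--Welsh conjecture for all simple graphs and for all $3$-edge-connected multigraphs. Its multiplicative version is proved for simple $3$-edge-connected graphs.
\end{abstract}

\maketitle

\section{Introduction}

For a connected graph $G$, the values $T_G(1,1)$, $T_G(2,0)$ and $T_G(0,2)$ of the Tutte polynomial count spanning trees, acyclic orientations and totally cyclic orientations. The conjecture of Merino and Welsh \cite{MW} asserts that
\begin{equation}\label{eq:MW}
\max(T_G(2,0),T_G(0,2))\geqslant T_G(1,1)
\end{equation}
whenever $G$ has neither loops nor bridges. Multiple edges are allowed. Conde and Merino \cite{CM} put forward the stronger inequality
\begin{equation}\label{eq:mult}
T_G(2,0)T_G(0,2)\geqslant T_G(1,1)^2.
\end{equation}

Inequality \eqref{eq:MW} is known for subcubic graphs and planar triangulations \cite{Tho}. V\'ali \cite{Vali} recently proved it for connected graphs with $n$ vertices and at most $1.64(n-1)$ or at least $2.55(n-1)$ edges. Inequality \eqref{eq:mult} is known, among other classes, for series--parallel graphs \cite{NR} and chordal graphs \cite{XDX}.

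Another approach keeps all graphs and replaces the number $2$ in \eqref{eq:mult} by a larger constant. Jackson \cite{Jac} obtained $3$. Beke, Cs\'aji, Csikv\'ari and Pituk \cite{BCCP2} obtained $2.9243$, and Csikv\'ari \cite{Csi} obtained $2.355$ and $2.35$. All these bounds hold for matroids, where the best constant is now known. The negative half of the next theorem is from \cite{BCCP1}. The positive half was conjectured in \cite{Csi} and proved by Liu \cite{Liu}, and Chen and Xie \cite{CX} gave a second proof.

\begin{Th}[\cite{BCCP1,Liu,CX}]\label{th:matroid}
Let $x_0=2.22668\ldots$ be the largest root of $x^3-9(x-1)$, and let $x\geqslant0$. The inequality $T_M(x,0)T_M(0,x)\geqslant T_M(1,1)^2$ holds for all loopless and coloopless matroids $M$ if and only if $x\geqslant x_0$.
\end{Th}

Any further improvement must therefore use a property that graphs have and general matroids lack. Our first result is such an improvement. It closes more than two thirds of the gap between $x_0$ and the conjectured value $2$.

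\begin{Th}\label{th:main}
If $G$ is a graph with no loops and no bridges, then for every $x\geqslant2.07$ we have
$$T_G(x,0)T_G(0,x)\geqslant T_G(1,1)^2.$$
\end{Th}

The same method gives an inequality at $x=2$. Let $\pi(M)$ be the number of parallel classes of $M$ with at least two elements.

\begin{Th}\label{th:two}
If $M$ is a graphic or cographic matroid with no loops and no coloops, then
$$T_M(1,1)\leqslant 2^{\pi(M)/16}\,T_M(2,0)^{17/32}\,T_M(0,2)^{15/32}.$$
\end{Th}

\begin{Cor}\label{cor:simple}
Let $G$ be a graph with no loops and no bridges. If $G$ is simple or $3$-edge-connected, then \eqref{eq:MW} holds. If $G$ is both, for instance if $G$ is simple and $3$-connected, then \eqref{eq:mult} holds.
\end{Cor}

The corollary follows by applying Theorem~\ref{th:two} to the cycle matroid of $G$ or to its dual, and by multiplying the two inequalities for the last statement. That statement is the graphic case of \cite[Conjecture 7.2]{Csi}. The corollary does not extend to matroids, see Section~\ref{sec:concluding}. We do not settle \eqref{eq:MW} for graphs that have both parallel edges and $2$-edge cuts.

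The reduction to series and parallel classes by deletion and contraction goes back to Jackson \cite{Jac} and is also used in \cite{CX}. Replacing one piece of a graph by another is an idea of Noble and Royle \cite{NR}. Harris's inequality was applied to this problem, in a different probability space, in \cite{BCCP2,Csi}. We combine these ideas with a comparison between $T_M(x,0)$ and random forests (Theorem~\ref{th:lemma}), and with a determinant bound of the kind found by Csikv\'ari and Szegedy \cite{CS}.

\bigskip
\noindent\textbf{Notation.} We write $\cG$ for the class of matroids that are graphic or cographic. The rank and corank of $M$ are $r(M)$ and $r^*(M)$, and $n(X)=|X|-r(X)$ is the nullity of a set $X$. A triangle is a $3$-element circuit. The odds of a probability $p<1$ are $p/(1-p)$. Euler's number is denoted by $\mathrm e$.

\bigskip
\noindent\textbf{Plan of the paper.}
\begin{itemize}
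\item Section~\ref{sec:prelim} sets up weighted versions of the three evaluations.
\item Section~\ref{sec:trees} shows that a random edge set is rarely a spanning tree.
\item Section~\ref{sec:lemma} contains the comparison with random forests.
\item Sections~\ref{sec:main} and \ref{sec:two} prove Theorems~\ref{th:main} and \ref{th:two}.
\item Section~\ref{sec:concluding} gives a matroid example and discusses what is left open.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Matroids and the Tutte polynomial}
We use the terminology of \cite{Oxl}. The Tutte polynomial is
$$T_M(x,y)=\sum_{X\subseteq E(M)}(x-1)^{r(M)-r(X)}(y-1)^{n(X)}.$$
It has non-negative coefficients and is multiplicative over direct sums. It satisfies $T_{M^*}(x,y)=T_M(y,x)$, and $T_M=T_{M\setminus e}+T_{M/e}$ if $e$ is neither a loop nor a coloop. For $x>0$ the value $T_M(x,0)$ is positive if $M$ is loopless and zero otherwise, and it is unchanged by deleting one of two parallel elements.

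The class $\cG$ is closed under minors, duality and series extension. Its members are regular, so they are binary and have no Fano minor. Deleting one of two parallel elements preserves connectivity, and so does contracting one of two series elements.

We prove the two theorems together, using two choices of parameters.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
 & $x$ & $\theta$ & $\omega$ & $\beta$\\ \hline
(I) & $2.07$ & $1/2$ & $1$ & $5/6$\\ \hline
(II) & $2$ & $17/32$ & $2^{1/16}$ & $7/8$\\ \hline
\end{tabular}
\end{center}
From now on one of these rows is fixed. Put $q=x-1$, $\gamma=2x/3$, $\bar\theta=1-\theta$ and
$$\Phi(M)=\omega^{\pi(M)}\,T_M(x,0)^{\theta}\,T_M(0,x)^{\bar\theta}.$$
Our goal is to show that every loopless and coloopless $M\in\cG$ satisfies
\begin{equation}\label{eq:goal}
T_M(1,1)\leqslant\Phi(M).
\end{equation}
Choice (II) gives Theorem~\ref{th:two}. Choice (I) gives Theorem~\ref{th:main}, since the coefficients of $T_G$ are non-negative.

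\subsection{Random subsets}
Let $N$ be a matroid and $p\in[0,1]^{E(N)}$. Let $X_p$ be the random set that contains each element $e$ with probability $p_e$, independently of the others.

\begin{Def}
For $a,p\in[0,1]^{E(N)}$ let
\begin{align*}
Z(N;a)&=\mathbb E\big[(-q)^{n(X_a)}\big],\\
F(N;p)&=\mathbb P(X_p\text{ is independent}),\\
B(N;p)&=\mathbb P(X_p\text{ is a basis}).
\end{align*}
A pair of numbers $(a,p)$ is \emph{admissible} if $0<a\leqslant1/x$ and $\gamma a\leqslant p<1$.
\end{Def}

If every $a_e$ equals $1/x$, then comparing the sums term by term gives
\begin{equation}\label{eq:TZ}
T_N(x,0)=x^{|E(N)|}q^{-r^*(N)}Z(N;a).
\end{equation}
If $e$ is not a loop, then $Z(N;a)=(1-a_e)Z(N\setminus e;a)+a_eZ(N/e;a)$, and $F$ satisfies the analogous identity.

Harris's inequality \cite{Har} says that an increasing event and a decreasing event are negatively correlated under a product measure. Being independent is a decreasing event and being spanning is an increasing one. Hence
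\begin{equation}\label{eq:harris}
B(N;p)\leqslant F(N;p)F(N^*;1-p).
\end{equation}

Suppose that $f,f'$ are parallel elements with admissible weights $(a,p)$ and $(a',p')$. To \emph{merge} them is to delete $f'$ and give $f$ the weights
$$a''=\frac{a+a'-(x+1)aa'}{1-xaa'},\qquad p''=\frac{p+p'-2pp'}{1-pp'}.$$
The odds of $p''$ are the sum of the odds of $p$ and $p'$.

\begin{Lemma}\label{lem:merge}
Merging divides $Z$ by $1-xaa'$, and it divides $F$ and $B$ by $1-pp'$. The pair $(a'',p'')$ is admissible.
\end{Lemma}

\begin{proof}
A set containing both $f$ and $f'$ has nullity one more than the same set without $f'$. So in $Z$ the absence of the pair has weight $(1-a)(1-a')$, and its presence has weight $a(1-a')+a'(1-a)-qaa'$. These add up to $1-xaa'$, and normalizing gives $a''$. For $F$ and $B$ the computation is the same with $0$ in place of $q$.

We have $a''>0$ because $1/a+1/a'\geqslant2x>x+1$. We have $a''\leqslant1/x$ because $1-xa''=(1-xa)(1-xa')/(1-xaa')$. Clearly $p''<1$. As $p''$ increases with $p$ and $p'$, it is enough to prove $p''\geqslant\gamma a''$ when $p=\gamma a$ and $p'=\gamma a'$. After clearing denominators and dividing by $\gamma aa'$, this inequality reads
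$$(x+1-2\gamma)-(x-\gamma^2)(a+a')+\gamma\big(2x-(x+1)\gamma\big)aa'\geqslant0.$$
The left side is affine in each of $a$ and $a'$. At the corners of $[0,1/x]^2$ it takes the positive values $1-x/3$, $x/9$, $x/9$ and $(x-1)/9$.
\end{proof}

\section{Warm-up: the probability of a spanning tree}\label{sec:trees}

In a uniform matroid of suitable rank, a random set of fixed density is a basis with a probability that is only polynomially small. In a graph this probability is exponentially small, and this is the source of our gain over Theorem~\ref{th:matroid}.

The next lemma is a weighted form of the determinant inequality of Csikv\'ari and Szegedy \cite{CS}, who also related it to spanning trees. Bounds of this strength for regular graphs go back to McKay \cite{McK}. We give a direct proof.

\begin{Lemma}\label{lem:det}
Let $K$ be a positive definite $m\times m$ matrix whose off-diagonal entries are non-positive, and let $0\leqslant\lambda_{uv}<1$ for $u<v$. Then
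$$\ln\det K\leqslant\tr K-m+\sum_{u<v,\ K_{uv}\neq0}\big(2\lambda_{uv}K_{uv}-\ln(1-\lambda_{uv}^2)\big).$$
\end{Lemma}

\begin{proof}
We use induction on the number of non-zero off-diagonal entries. For a diagonal matrix the claim follows from $\ln t\leqslant t-1$. Put
$$\Lambda(K)=\ln\det K-\tr K-2\sum_{u<v}\lambda_{uv}K_{uv}.$$
Suppose that $K_{uv}<0$, and let $\lambda=\lambda_{uv}$ and $U=\{u,v\}$. It suffices to change the block $K_{UU}$ so that the new matrix $K'$ is positive definite, $K'_{uv}=0$, and $\Lambda(K')\geqslant\Lambda(K)+\ln(1-\lambda^2)$.

Let $R$ be the set of the other indices. The inverse of a positive definite matrix with non-positive off-diagonal entries is entrywise non-negative. Hence $Q=K_{UR}K_{RR}^{-1}K_{RU}$ is entrywise non-negative. The Schur complement $S=K_{UU}-Q$ is positive definite and $S_{uv}<-Q_{uv}\leqslant0$. Choose $s\in[0,1)$ with $sS_{uv}=-Q_{uv}$, and put
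$$S'=sS+(1-s)I,\qquad K'_{UU}=Q+S'.$$
Then $K'$ is positive definite and $K'_{uv}=0$. Moreover $\Lambda(K')-\Lambda(K)=g(S')-g(S)$, where
$$g(S)=\ln\det S-\tr(S\Gamma),\qquad\Gamma=\begin{pmatrix}1&\lambda\\ \lambda&1\end{pmatrix}.$$
The function $g$ is concave, its maximum is $g(\Gamma^{-1})=-2-\ln(1-\lambda^2)$, and $g(I)=-2$. Therefore
$$g(S')\geqslant sg(S)+(1-s)g(I)\geqslant g(S)+\ln(1-\lambda^2).\qedhere$$
\end{proof}

\begin{Lemma}\label{lem:tree}
Let $N\in\cG$ and $p\in[0,1]^{E(N)}$. If $k$ of the numbers $p_e$ lie in $[1/3,2/3]$, then $B(N;p)\leqslant\exp(-0.0708k)$.
\end{Lemma}

\begin{proof}
Since $B(N;p)=B(N^*;1-p)$, we may assume that $N$ is the cycle matroid of a connected graph. The function $B$ is affine in each $p_e$. So we may assume that the $k$ given probabilities are $1/3$ or $2/3$, and that the others are $0$ or $1$. If $B\neq0$, delete or contract the other edges accordingly. We are left with a connected graph with $k$ edges, whose odds $c_e$ are $1/2$ or $2$.

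Let $L$ be the Laplacian with conductances $c_e$, with the row and column of one vertex removed. The matrix-tree theorem gives $B=\det L/\prod_e(1+c_e)$. Put $\lambda_e=0.18$ if $c_e=1/2$, and $\lambda_e=1/2$ if $c_e=2$. Apply Lemma~\ref{lem:det} to $K=L/\mathrm e$, where $\lambda_{uv}$ is the largest $\lambda_e$ on an edge between $u$ and $v$. The terms $-m$ on the two sides cancel, and we get
$$\ln\det L\leqslant\sum_e\left(\frac{2c_e(1-\lambda_e)}{\mathrm e}-\ln(1-\lambda_e^2)\right).$$
Here loops contribute nothing. An edge at the removed vertex contributes $c_e/\mathrm e$, which is at most its term because $\lambda_e\leqslant1/2$. After subtracting $\ln(1+c_e)$, the term of an edge is $-0.07086\ldots$ if $c_e=1/2$, and $-0.07517\ldots$ if $c_e=2$.
\end{proof}

\section{The main lemma}\label{sec:lemma}

The aim of this section is the following lower bound on $Z$.

\begin{Th}\label{th:lemma}
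Let $N\in\cG$ be simple, and let $(a_e,p_e)$ be admissible for every $e$. Then
$$Z(N;a)\geqslant F(N;p)^\beta.$$
\end{Th}

Contracting an element $e$ creates parallel pairs, and merging them causes a loss. We will show that the triangles through $e$ also make $F(N/e)$ small enough to pay for it.

Let $\{e,f_i,f_i'\}$, $1\leqslant i\leqslant k$, be the triangles of $N$ through $e$. Since $N$ is simple and binary, the non-trivial parallel classes of $N/e$ are the pairs $\{f_i,f_i'\}$. Let $N'$ be the simple matroid obtained from $N/e$ by merging the $i$th pair into one element $\ell_i$, for each $i$. Call $e$ \emph{good} if no circuit of $N'$ contains more than two of the elements $\ell_i$.

\begin{Lemma}\label{lem:good}
Every non-empty simple matroid $N\in\cG$ has a good element.
\end{Lemma}

\begin{proof}
If $N$ is graphic, then every element is good, because all the edges $\ell_i$ meet the contracted vertex.

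Let $N$ be the bond matroid of a connected graph. Every edge cut of the graph has at least three edges, and the triangles of $N$ are the $3$-edge cuts. It suffices to find an edge in at most two of them. Write $d(X)$ for the number of edges leaving a vertex set $X$. If no set $X$ has $|X|\geqslant2$ and $d(X)=3$, then there is at most one $3$-edge cut. Otherwise take a minimal such $X$. It contains both ends of a non-loop edge $e$, since otherwise $d(X)\geqslant6$.

Suppose that $d(Y)=3$ and that $e$ leaves $Y$. Then $X\cap Y$ and $X\setminus Y$ are non-empty. If neither $Y$ nor its complement lies in $X$, then the inequalities
$$d(X\cap Y)+d(X\cup Y)\leqslant6,\qquad d(X\setminus Y)+d(Y\setminus X)\leqslant6$$
force $d(X\cap Y)=d(X\setminus Y)=3$. This would make $d(X)$ even. So one side of the cut is a proper subset of $X$. By minimality it is a single vertex, and hence an end of $e$.
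\end{proof}

\begin{Lemma}\label{lem:ratio}
Let $e$ be good and let all probabilities lie in $(0,1)$. Put $z_i=p_{f_i}p_{f_i'}$ and $t_i=z_i/(1-z_i)$. Then
$$F(N\setminus e;p)\geqslant\Big(1+\sum_{i=1}^kt_i\Big)F(N/e;p).$$
\end{Lemma}

\begin{proof}
Let the weight $c(J)$ of a set $J$ be the product of the odds of its elements. Write $c_i,c_i'$ for the odds of $f_i,f_i'$. Then $\ell_i$ has odds $d_i=c_i+c_i'$, and $t_i=c_ic_i'/(1+d_i)$. A \emph{lift} of $J\subseteq E(N')$ is obtained by replacing each $\ell_i\in J$ with $f_i$ or $f_i'$. The lifts of $J$ have total weight $c(J)$.

Among the independent sets of $N\setminus e$, let those that do not span $e$ have total weight $W$, and let those that span $e$ have total weight $W'$. We must show that $W'\geqslant W\sum_it_i$.

The sets counted by $W$ are the lifts of the independent sets of $N'$. Fix $i$ and consider the independent sets $J$ of $N'$ with $\ell_i\notin J$. Let $W_i^0$ be the weight of those for which $J+\ell_i$ is independent, and let $W_i^1$ be the weight of the others. Then
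$$W=(1+d_i)W_i^0+W_i^1.$$

We exhibit two disjoint families counted by $W'$. First, if $J$ is counted by $W_i^0$, then any lift of $J$ together with $f_i$ and $f_i'$ is independent and spans $e$. These sets have total weight $\sum_ic_ic_i'W_i^0$.

Second, let $X\subseteq E(N')$ have nullity one, and let $C$ be its circuit. In a binary representation of $N$, a lift of $C$ has sum $0$ or $e$, and exchanging $f_i$ with $f_i'$ changes the sum by $e$. If the sum is $e$, then the lift of $X$ is independent in $N$ and spans $e$. We claim that such lifts carry at least the fraction
$$\sum_{i:\,\ell_i\in C}s_i(1-s_i),\qquad s_i=c_i/d_i,$$
of the weight $c(X)$. Since $e$ is good, the sum has at most two terms. If it has one term, the fraction is $s_i$ or $1-s_i$. If it has two, then after possibly exchanging the names of $f_j$ and $f_j'$ the fraction is
$$s_i(1-s_j)+s_j(1-s_i)=s_i(1-s_i)+s_j(1-s_j)+(s_i-s_j)^2.$$
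This proves the claim.

The sets $X$ with $\ell_i\in C$ are exactly the sets $J+\ell_i$ with $J$ counted by $W_i^1$. So the second family has weight at least $\sum_ic_ic_i'W_i^1/d_i$. Altogether,
$$W'\geqslant\sum_ic_ic_i'\left(W_i^0+\frac{W_i^1}{d_i}\right)\geqslant W\sum_i\frac{c_ic_i'}{1+d_i}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lemma}]
We use induction on $|E(N)|$, the empty matroid being trivial. Since $F$ is decreasing in each $p_f$, we may assume that $p_f=\gamma a_f$ for all $f$. In particular $p_f\leqslant2/3$. Choose a good element $e$, and put $t=\sum_it_i$ and $\eta=9/(4x)-1$. Then $0<t_i\leqslant4/5$ and $0<\eta\leqslant1/8$.

Lemma~\ref{lem:merge} and the induction hypothesis for $N'$ give $Z(N/e;a)\geqslant\kappa F(N/e;p)^\beta$, where
$$\kappa=\prod_i\frac{1-(1+\eta)z_i}{(1-z_i)^\beta}=\prod_i(1-\eta t_i)(1+t_i)^{\beta-1}.$$
We have $\ln(1-\eta t_i)\geqslant-\eta t_i-\eta^2t_i^2$ and $\ln(1+t_i)\leqslant t_i-t_i^2/4$. As $\eta^2\leqslant(1-\beta)/4$, it follows that
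\begin{equation}\label{eq:kappa}
\ln\kappa\geqslant-(\eta+1-\beta)t.
\end{equation}

Let $y=F(N/e;p)/F(N\setminus e;p)$. By Lemma~\ref{lem:ratio} we have $0\leqslant y\leqslant1/(1+t)$. The induction hypothesis for $N\setminus e$ and Bernoulli's inequality give
\begin{align*}
Z(N;a)&\geqslant F(N\setminus e;p)^\beta\big(1-a_e+a_e\kappa y^\beta\big),\\
F(N;p)^\beta&\leqslant F(N\setminus e;p)^\beta\big(1-\beta\gamma a_e(1-y)\big).
\end{align*}
So it is enough to show that $\kappa y^\beta+\beta\gamma(1-y)-1\geqslant0$ on $[0,1/(1+t)]$. This function of $y$ is concave. Its value at $0$ is $\xi=\beta\gamma-1$, which is $0.15$ for (I) and $1/6$ for (II). At the other endpoint the inequality becomes
$$\kappa(1+t)^{1-\beta}\geqslant1-\xi t.$$
This is clear if $\xi t\geqslant1$. Otherwise, by \eqref{eq:kappa}, it suffices to show that
$$h(t)=-(\eta+1-\beta)t+(1-\beta)\ln(1+t)-\ln(1-\xi t)$$
is non-negative on $[0,1/\xi)$. Now $h(0)=0$, and the Cauchy--Schwarz inequality gives
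$$h'(t)=\frac{1-\beta}{1+t}+\frac1{1/\xi-t}-(\eta+1-\beta)\geqslant\frac{(1+\sqrt{1-\beta})^2}{1+1/\xi}-(\eta+1-\beta).$$
The right side is $0.2586\ldots-0.2536\ldots>0$ for (I), and $0.2617\ldots-0.25>0$ for (II).
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

Call an element \emph{single} if it lies in no $2$-element circuit and in no $2$-element cocircuit. We first prove \eqref{eq:goal}, for both choices of parameters, when there are no single elements.

\begin{Prop}\label{prop:nosingle}
If $M\in\cG$ is connected and has no loops, coloops or single elements, then $T_M(1,1)\leqslant\Phi(M)$.
\end{Prop}

\begin{proof}
If a $2$-circuit meets a $2$-cocircuit, then they coincide and form a component. So, unless $M=U_{1,2}$, the non-trivial parallel and series classes partition $E(M)$.

\medskip
\noindent\textbf{Step 1: at most two classes.} We use that $x\geqslant2$, that $\theta,\bar\theta\geqslant15/32$, and that $2^{15/32}>4/3$. If $M$ is $U_{1,j}$ or $U_{j-1,j}$, then $T_M(x,0)$ and $T_M(0,x)$ are $x$ and $x+\dots+x^{j-1}$ in some order. Hence
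$$\Phi(M)\geqslant2(2^{j-1}-1)^{15/32}\geqslant j=T_M(1,1).$$
If there are two classes, then $M$ is a cycle of length $j'+1$ with one edge replaced by $j$ parallel edges, where $j,j'\geqslant2$. Here $T_M(x,0)=x+\dots+x^{j'}$ and $T_M(0,x)=x+\dots+x^j$. Since $(2^{j+1}-2)^{15/32}\geqslant j+\frac14$ for $j\geqslant2$, we get
$$\Phi(M)\geqslant(j+\tfrac14)(j'+\tfrac14)\geqslant jj'+1=T_M(1,1).$$

\medskip
\noindent\textbf{Step 2: one element for each class.} Assume that there are at least three classes. Form $H$ by deleting all but one element of each parallel class and contracting all but one element of each series class. Then $H\in\cG$ is connected and has at least three elements. If $g\in E(H)$ stands for a class of size $j=j(g)$, put
$$(a_g,b_g,p_g)=\begin{cases}\big(x^{-1},\,x^{-j},\,\frac j{j+1}\big)&\text{for a parallel class},\\[2pt] \big(x^{-j},\,x^{-1},\,\frac1{j+1}\big)&\text{for a series class}.\end{cases}$$
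The pairs $(a_g,p_g)$ and $(b_g,1-p_g)$ are admissible.

We evaluate \eqref{eq:TZ} for $M$. By Lemma~\ref{lem:merge}, a parallel class acts in $Z$ as one element of weight $1/x$, times the factor $(q/x)^{j-1}$. A circuit contains a series class entirely or avoids it, so a series class acts as one element of weight $x^{-j}$. This gives the first identity below, and duality gives the second:
$$T_M(x,0)=\frac{Z(H;a)}{q^{r^*(H)}\prod_ga_g},\qquad T_M(0,x)=\frac{Z(H^*;b)}{q^{r(H)}\prod_gb_g}.$$
Counting bases, we also have $T_M(1,1)=B(H;p)\prod_g(j(g)+1)$. Since either $\theta=1/2$ or $q=1$, it follows that
\begin{equation}\label{eq:quot}
\frac{T_M(1,1)}{\Phi(M)}=\frac{B(H;p)}{Z(H;a)^\theta Z(H^*;b)^{\bar\theta}}\prod_gw_g.
\end{equation}
Here $w_g=(j+1)\sqrt q\,a_g^\theta b_g^{\bar\theta}$ for a series class, and $w_g$ is the same expression divided by $\omega$ for a parallel class.

For $j=2$ both kinds of class give $w_g=w:=3\sqrt q\,x^{-1-\theta}$. We have
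$$\ln w=0.04111\ldots\ \text{ for (I)},\qquad\ln w=0.03723\ldots\ \text{ for (II)}.$$
Raising $j$ by one multiplies $w_g$ by at most $\frac{j+2}{j+1}x^{-\bar\theta}$. Hence
\begin{equation}\label{eq:w}
w_g\leqslant4\sqrt q\,x^{-2}\leqslant1\ \text{ if }j=3,\qquad w_g\leqslant\tfrac54\,2^{-15/32}<1/w\ \text{ if }j\geqslant4.
\end{equation}

\medskip
\noindent\textbf{Step 3: applying the main lemma.} The matroid $H$ may have non-trivial parallel and series classes of its own, and these are disjoint. Merge each parallel class of $H$, one element at a time, with the weights $(a,p)$. Merge each parallel class of $H^*$ in the same way with the weights $(b,1-p)$. Within a class, take the elements in order of increasing $j(g)$.

For each of these merges, let $z$ be the product of the two probabilities, and let $\zeta$ be $x$ times the product of the two $a$-weights or $b$-weights. Admissibility gives $\zeta\leqslant\min(9z/8,1/2)$. By Lemma~\ref{lem:merge} and Theorem~\ref{th:lemma},
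$$Z(H;a)\geqslant L:=F(H;p)^\beta\prod_{\text{merges in }H}\frac{1-\zeta}{(1-z)^\beta}.$$
Likewise $Z(H^*;b)\geqslant L^*$, with $L^*$ defined from $H^*$. We have $L^*\leqslant1$, because it is a power of a probability times the factors $1-\zeta$. As $\bar\theta\leqslant\theta$, inequality \eqref{eq:harris} yields
$$Z(H;a)^\theta Z(H^*;b)^{\bar\theta}\geqslant(LL^*)^\theta\geqslant B(H;p)^{\beta\theta}\prod_{\text{all merges}}\frac{(1-\zeta)^\theta}{(1-z)^{\beta\theta}}.$$

Let $H'$, with probabilities $p'$, be the minor of $H$ obtained by carrying out both kinds of merge. Lemma~\ref{lem:merge} and its dual give $B(H;p)=B(H';p')\prod(1-z)$. Substituting into \eqref{eq:quot}, we obtain
\begin{equation}\label{eq:quot2}
\frac{T_M(1,1)}{\Phi(M)}\leqslant B(H';p')^{1-\beta\theta}\prod_gw_g\prod_{\text{all merges}}\mu(z),
\end{equation}
where
$$\mu(z)=(1-z)\big(1-\min(9z/8,1/2)\big)^{-17/32}.$$
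The function $\mu$ is decreasing and $\mu(0)=1$. Also $\ln\mu(1/9)=-0.0468\ldots$ and $\ln\mu(2/9)=-0.0984\ldots$, so
\begin{equation}\label{eq:mu}
\mu(1/9)<w^{-1},\qquad\mu(2/9)<w^{-2}.
\end{equation}

\medskip
\noindent\textbf{Step 4: collecting the factors.} Each element $h$ of $H'$ comes from a parallel or series class $Y$ of $H$, possibly with one element. Let $\Pi_h$ be the product of the factors $w_g$ and $\mu(z)$ that belong to $Y$. We claim that $\Pi_h\leqslant w$ always, and that $\Pi_h\leqslant1$ if $p'_h\notin[1/3,2/3]$. The estimates \eqref{eq:w} and \eqref{eq:mu} do not depend on the kind of class, so we may assume that $Y$ is a parallel class.

If no $g\in Y$ has $j(g)=2$, then $\Pi_h\leqslant1$. Suppose that some $g$ does. The elements with $j=2$ are merged first. They have probability at least $1/3$, and merging increases the probability. So each merge among them has $z\geqslant1/9$ and cancels one factor $w$. This proves $\Pi_h\leqslant w$.

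Now let $p'_h\notin[1/3,2/3]$. Then $p'_h>2/3$, so the odds of the elements of $Y$ add up to more than $2$. We find one more factor $1/w$.
\begin{itemize}
\item If some $g\in Y$ has $j(g)\geqslant4$, then $w_g<1/w$.
\item Suppose that the largest $j(g)$ is $3$. The last merge joins odds $3$ to odds at least $1/2$, or odds $1/3$ to odds more than $5/3$. It has $z>1/9$, and it has not been used yet.
\item Suppose that all $j(g)$ are $2$. The last merge joins odds at least $2$ to odds at least $1/2$. It has $z\geqslant2/9$, so it cancels two factors $w$.
\end{itemize}
This proves the claim.

Let $k$ be the number of elements $h$ with $p'_h\in[1/3,2/3]$. By Lemma~\ref{lem:tree}, the right side of \eqref{eq:quot2} is at most
$$\exp\big(k\,(\ln w-0.0708(1-\beta\theta))\big).$$
The number $0.0708(1-\beta\theta)$ is $0.0413$ for (I) and $0.03788\ldots$ for (II). In both cases it exceeds $\ln w$.
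\end{proof}

It remains to remove the single elements. Suppose that \eqref{eq:goal} fails. Choose a counterexample $M\in\cG$ with as few single elements as possible, and subject to that with as few elements as possible. Both sides of \eqref{eq:goal} are multiplicative, so $M$ is connected. By Proposition~\ref{prop:nosingle} it has a single element $e$.

The matroids $M\setminus e$ and $M/e$ have no loops or coloops. Every parallel or series pair of $M$ survives in both. So they have fewer single elements than $M$, and they satisfy \eqref{eq:goal}. Put
$$u=\frac{T_{M/e}(x,0)}{T_M(x,0)},\quad\delta=\frac{T_{M\setminus e}(0,x)}{T_M(0,x)},\quad D=\frac{T_{M\setminus e}(1,1)}{\Phi(M)},\quad C=\frac{T_{M/e}(1,1)}{\Phi(M)}.$$
Let $k$ be the number of triangles through $e$ in the simplification of $M$. Then $\pi(M\setminus e)=\pi(M)$ and $\pi(M/e)\leqslant\pi(M)+k$. Deletion and contraction give
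\begin{equation}\label{eq:DC}
D+C>1,\qquad D\leqslant(1-u)^\theta\delta^{\bar\theta},\qquad C\leqslant\omega^ku^\theta(1-\delta)^{\bar\theta}.
\end{equation}
If $\omega^k=1$, then H\"older's inequality gives $D+C\leqslant1$, a contradiction. This always applies under choice (I), so Theorem~\ref{th:main} is proved.\qed

\section{Proof of Theorem~\ref{th:two}}\label{sec:two}

We now take choice (II), and we must handle the case $k\geqslant1$ in \eqref{eq:DC}. For this we need to know how the triangles through $e$ restrict $u$, $D$ and $C$.

\begin{Lemma}\label{lem:triangles}
Let $M$ be a loopless regular matroid, and let $\{e,f_i,f_i'\}$, $1\leqslant i\leqslant k$, be triangles that span distinct lines, where $k\geqslant0$.

\noindent(a) We have $T_M(2,0)\geqslant(k+2)\,T_{M/e}(2,0)$.

\noindent(b) If $k\geqslant1$, then $T_{M\setminus e}(1,1)\geqslant\frac k{k+2}\,T_M(1,1)$.
\end{Lemma}

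\begin{proof}
(a) We use induction on $|E(M)|$. If an element is parallel to $e$, then the right side is zero. Other parallel elements can be deleted, so assume that $M$ is simple. At the point $(2,0)$ the deletion--contraction identity holds for every non-loop, including coloops.

Suppose that $g\neq e$ lies on none of the lines and in no plane spanned by two of them. Then $M\setminus g$ and $M/g$ both satisfy the hypothesis with the same $k$, and adding their inequalities proves the claim. So assume that there is no such $g$.

Fix a binary representation, in which $f_i'=f_i+e$. The elements $f_1,\dots,f_k$ are independent in $M/e$. Indeed, a circuit among them has at least three elements. Contracting all but three of these in $M$ would leave three coplanar lines through $e$, which form a Fano plane.

Every remaining element has the form $f_i+f_j+\varepsilon e$ with $\varepsilon\in\{0,1\}$. Regard it as an edge $ij$ with label $\varepsilon$. If a cycle of such edges had odd label sum, then contracting all but two of its edges would again give a Fano plane. So, after exchanging $f_i$ and $f_i'$ for suitable $i$, all labels are $0$.

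Thus $M$ is the cycle matroid of a graph $G$ on vertices $v,v',v_1,\dots,v_k$, with $e=vv'$, $f_i=vv_i$, $f_i'=v'v_i$, and with some edges $v_iv_j$. The simplification of $G/e$ is $G-v'$. Given an acyclic orientation of $G-v'$, order the vertices compatibly with it. Inserting $v'$ into any of the $k+2$ gaps determined by its $k+1$ neighbours gives $k+2$ distinct acyclic extensions.

(b) Take a totally unimodular representation. Kirchhoff's formula (see \cite{Lyo}) says that the proportion of bases avoiding $e$ is the squared length of the projection of the unit vector $\mathbf 1_e$ onto the kernel of the matrix. The sum of the $k$ suitably signed triangles is a kernel vector with entry $k$ at $e$ and $2k$ further entries $\pm1$. So the squared length is at least $k^2/(k^2+2k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two}]
We continue with the counterexample $M$ and the element $e$ from \eqref{eq:DC}. The case $k=0$ was excluded there. Lemma~\ref{lem:triangles}(a), applied to $M$ and then to $M^*$ with no triangles, gives
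$$u\leqslant\frac1{k+2},\qquad\delta\leqslant\frac12.$$
We show that $D+C\leqslant1$ in each of three cases.

\medskip
\noindent\textbf{Case 1: $k\geqslant6$.} By Lemma~\ref{lem:triangles}(b),
$$D+C\leqslant\frac{k+2}kD\leqslant\frac43\cdot2^{-15/32}<1.$$

\medskip
\noindent\textbf{Case 2: $2\leqslant k\leqslant5$, or $k=1$ and $\delta\leqslant0.475$.} Let $D_0$ and $C_0$ be the upper bounds for $D$ and $C$ in \eqref{eq:DC}. Their sum is a concave function of $(u,\delta)$. Its partial derivatives are
$$\theta\left(\frac{C_0}u-\frac{D_0}{1-u}\right)\qquad\text{and}\qquad\bar\theta\left(\frac{D_0}\delta-\frac{C_0}{1-\delta}\right).$$
The table lists $D_0$ and $C_0$, rounded up, at the largest allowed values of $u$ and $\delta$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$k$ & $u$ & $\delta$ & $D_0$ & $C_0$ & sum\\ \hline
$1$ & $1/3$ & $0.475$ & $0.5688$ & $0.4307$ & $0.9995$\\ \hline
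$2$ & $1/4$ & $1/2$ & $0.6202$ & $0.3773$ & $0.9975$\\ \hline
$3$ & $1/5$ & $1/2$ & $0.6419$ & $0.3500$ & $0.9919$\\ \hline
$4$ & $1/6$ & $1/2$ & $0.6559$ & $0.3318$ & $0.9877$\\ \hline
$5$ & $1/7$ & $1/2$ & $0.6658$ & $0.3192$ & $0.9850$\\ \hline
\end{tabular}
\end{center}
In each row $\frac1{k+1}<C_0/D_0<1$, so both partial derivatives are positive at the listed corner. By concavity this corner maximizes $D_0+C_0$ over the allowed rectangle. Hence $D+C<1$.

\medskip
\noindent\textbf{Case 3: $k=1$ and $\delta>0.475$.} Let $\widehat M\in\cG$ be obtained from $M$ by adding an element in series with $e$. It has no loops or coloops, and it has fewer single elements than $M$. So it satisfies \eqref{eq:goal}, although it is larger than $M$. We have $\pi(\widehat M)=\pi(M)$ and
$$T_{\widehat M}(s,t)=s\,T_{M\setminus e}(s,t)+T_M(s,t).$$
Thus \eqref{eq:goal} for $\widehat M$ says that $2D+C\leqslant(3-2u)^\theta$. Add the bound for $C$ from \eqref{eq:DC}, and note that $\omega=2^{\theta-\bar\theta}$. H\"older's inequality then gives
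$$2(D+C)\leqslant(3-2u)^\theta+(2u)^\theta\left(\frac{1-\delta}2\right)^{\bar\theta}\leqslant3^{17/32}\cdot1.2625^{15/32}=1.9995\ldots<2.$$

All three cases contradict \eqref{eq:DC}.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

Corollary~\ref{cor:simple} fails for general matroids. Let $m$ be a large multiple of $7$, and let $M$ be the truncation to rank $9m/7$ of the direct sum of $m$ triangles. This matroid is simple. It is also cosimple, since its hyperplanes have fewer than $2m$ of the $3m$ elements.

The number of bases of $M$ is the coefficient of $t^{9m/7}$ in $(1+3t+3t^2)^m$, which has order $7^m/\sqrt m$ by the local limit theorem. The value $T_M(2,0)$ counts the sets containing no broken circuit. Such a set meets each triangle in one of six ways, so $T_M(2,0)\leqslant6^m$. Finally $T_M(0,2)\leqslant T_M(2,2)=8^m$. As $48<49$, the matroid $M$ violates \eqref{eq:mult}, and $M\oplus M^*$ violates \eqref{eq:MW}. So \cite[Conjecture 7.2]{Csi} holds for graphs but not for all simple cosimple matroids. The example is in the spirit of \cite{BCCP1}, and we claim no priority for it.

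For an arbitrary loopless and bridgeless graph $G$ with cycle matroid $M$, applying Theorem~\ref{th:two} to $M$ and $M^*$ gives
$$T_G(1,1)^2\leqslant2^{(\pi(M)+\pi(M^*))/16}\,T_G(2,0)T_G(0,2).$$
The best constant in Theorem~\ref{th:main} lies in $[2,2.07]$, since two parallel edges show that it is at least $2$. We have not been able to prove that it equals $2$. The induction at the end of Section~\ref{sec:main} reduces this question to the following case.

\begin{?}
Does \eqref{eq:mult} hold for every $2$-connected graph in which each edge lies in a $2$-cycle or in a $2$-edge cut?
\end{?}

\begin{thebibliography}{99}

\bibitem{BCCP1} C. Beke, G. K. Cs\'aji, P. Csikv\'ari and S. Pituk, The Merino--Welsh conjecture is false for matroids, \emph{Adv. Math.} 446 (2024), 109674.

\bibitem{BCCP2} C. Beke, G. K. Cs\'aji, P. Csikv\'ari and S. Pituk, Permutation Tutte polynomial, \emph{European J. Combin.} 120 (2024), 104003.

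\bibitem{CX} J. Chen and J. Xie, A direct inductive proof of the sharp Merino--Welsh threshold for matroids, arXiv:2610.06589.

\bibitem{CM} R. Conde and C. Merino, Comparing the number of acyclic and totally cyclic orientations with that of spanning trees of a graph, \emph{Int. J. Math. Combin.} 2 (2009), 79--89.

\bibitem{Csi} P. Csikv\'ari, Around the Merino--Welsh conjecture: improving Jackson's inequality, \emph{European J. Combin.} 137 (2026), 104402; arXiv:2502.19196.

\bibitem{CS} P. Csikv\'ari and B. Szegedy, On Sidorenko's conjecture for determinants and Gaussian Markov random fields, arXiv:1801.08425.

\bibitem{Har} T. E. Harris, A lower bound for the critical probability in a certain percolation process, \emph{Proc. Cambridge Philos. Soc.} 56 (1960), 13--20.

\bibitem{Jac} B. Jackson, An inequality for Tutte polynomials, \emph{Combinatorica} 30 (2010), 69--81.

\bibitem{Liu} Liu, proof of the sharp Merino--Welsh threshold for matroids, 2026; cited here as reported in \cite{CX}.

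\bibitem{Lyo} R. Lyons, Determinantal probability measures, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 98 (2003), 167--212.

\bibitem{McK} B. D. McKay, Spanning trees in regular graphs, \emph{European J. Combin.} 4 (1983), 149--160.

\bibitem{MW} C. Merino and D. Welsh, Forests, colorings and acyclic orientations of the square lattice, \emph{Ann. Comb.} 3 (1999), 417--429.

\bibitem{NR} S. D. Noble and G. F. Royle, The Merino--Welsh conjecture holds for series--parallel graphs, \emph{European J. Combin.} 38 (2014), 24--35.

\bibitem{Oxl} J. Oxley, \emph{Matroid Theory}, Oxford University Press, 1992.

\bibitem{Tho} C. Thomassen, Spanning trees and orientations of graphs, \emph{J. Comb.} 1 (2010), 101--111.

\bibitem{Vali} B. V\'ali, The Merino--Welsh conjecture for sparse and dense graphs, arXiv:2611.15008.

\bibitem{XDX} S. Xu, F. Dong and K. Xu, The multiplicative Merino--Welsh inequality for chordal graphs, arXiv:2610.25817.

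\end{thebibliography}

\end{document}
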